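# Amalgamation in varieties of groups and of lattice-ordered groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a variety of groups has the amalgamation property if and only if it is abelian or is the variety of all groups. This settles Problem 6 of Hanna Neumann's *Varieties of Groups* (1967). We also prove that no nonabelian variety of lattice-ordered groups has the amalgamation property, which answers a question of Powell and Tsinakis.

## 1. Introduction

A *span* in a class $\mathcal K$ of algebras is a pair of embeddings $i\colon A\to B$ and $j\colon A\to C$ between members of $\mathcal K$. An *amalgam* of the span is a pair of embeddings $\alpha\colon B\to D$ and $\beta\colon C\to D$ with $D\in\mathcal K$ and $\alpha i=\beta j$. The class has the *amalgamation property* (AP) if every span has an amalgam.

### Previous results

**Groups.** The variety of all groups has AP by Schreier's theorem on amalgamated free products. Every variety of abelian groups also has AP. Hanna Neumann asked whether there are other examples [12, Problem 6]; see also [10, p. 422]. Bergman [2] records this as a longstanding open question.

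Several cases were known.

- B. H. Neumann gave a span of finite nilpotent groups with no soluble amalgam; see [7, §2].
- Meskin [11] excluded certain varieties of exponent zero.
- AP fails in every proper variety that contains a nonabelian finite group; compare [10, 12].

The last two statements are quoted from memory, and no proof below uses them. Finite groups cannot decide the problem, because Ol'shanskii [13] constructed a nonabelian variety in which all finite groups are abelian. Ivanov and Storozhev [9] constructed continuum many varieties in which all periodic groups are abelian.

**Lattice-ordered groups ($\ell$-groups).** Powell and Tsinakis asked whether any nonabelian variety of $\ell$-groups has AP [3, Problem 1.27]. The survey [6, §6] lists this as open.

- Pierce [14] proved that the variety of abelian $\ell$-groups has AP and that the variety of all $\ell$-groups does not.
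- Gurchenkov [8] proved that every variety with AP is *representable*: its members are subdirect products of totally ordered groups.
- Powell and Tsinakis [15] excluded the representable varieties containing either of the Medvedev varieties $\mathsf M^+$ and $\mathsf M^-$.

### New results

**Theorem A.** *A variety of groups has AP if and only if it is abelian or is the variety of all groups. In every other variety, some span of finitely generated groups has no amalgam.*

**Theorem B.** *Every variety of $\ell$-groups with AP consists of abelian $\ell$-groups.*

Theorem A follows from a result that does not require closure under quotients. We write $x^g=g^{-1}xg$ and $[x,g]=x^{-1}x^g$. For $y\in G$, let $[y,G]$ be the subgroup generated by all $[y,g]$ with $g\in G$. It is normal in $G$. We write $Z^H$ for the normal closure of $Z$ in $H$.

**Theorem C.** *Let $\mathcal K$ be a class of groups closed under isomorphisms, subgroups and finite direct products. Suppose that every span of finitely generated members of $\mathcal K$ has an amalgam in $\mathcal K$. Suppose also that some $G\in\mathcal K$ contains one of the following:*

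- *(a) an element $y\ne1$ with $y\in[y,G]$;*
- *(b) a noncentral element of prime order;*
- *(c) a commutator of infinite order.*

*Then $\mathcal K$ satisfies no nontrivial group law.*

In particular, a nonabelian quasivariety of torsion-free groups with AP satisfies no nontrivial law, and so contains all free groups.

### Method

Cigoli, Gray and Van der Linden [4] study commutators by changing the surrounding object. The Higgins commutator $[K,L]$ is independent of the ambient object, whereas its normal closure, the Huq commutator, need not be. They compare the two in new ambient objects built as kernel pairs.

A similar contrast appears in amalgams. Commutation and non-commutation survive every embedding, while a normal closure can be forced to grow. Lemma 1 produces the growth, using either the kernel pair $G\times G$ of $G\to1$ or the graph of a character. The same graph construction gives Lemma 5, the central step for $\ell$-groups. No theorem of [4] is needed.

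The induction along a word in Section 2 adapts Abért's proof that separating permutation groups satisfy no law [1]. The transvections in Lemma 3 are suggested by B. H. Neumann's example. Uniqueness of roots is a familiar obstruction to amalgamating ordered groups; compare [5, 15]. The last step of Section 3 uses the expansion behind Fox's free differential calculus.

Section 2 is self-contained apart from Schreier's theorem. Section 3 uses Gurchenkov's theorem and standard facts about ordered groups.

## 2. Groups

Let $\mathcal K$ satisfy the hypotheses of Theorem C.

**Lemma 1.** *There are $m\in\{2,3,\dots,\infty\}$, a finitely generated $H\in\mathcal K$, an element $c\in H$ and a finite set $S\subseteq H$ such that, with $Z=\langle S\rangle$:*

1. *$c$ and all elements of $S$ have order $m$;*
2. *$\langle c,Z\rangle=\langle c\rangle\times Z$;*
3. *$c\in Z^H$.*

*Proof.* We give two constructions and then show that one of them applies.

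*The diagonal construction.* Suppose that $1\ne y\in G\in\mathcal K$ and that some power $y^k$ lies in $[y,G]$ and has the same order as $y$. We may assume that $G$ is finitely generated. Put
$$H=G\times G,\qquad c=(y^k,1),\qquad S=\{(y,y)\}.$$
Conditions 1 and 2 are clear. The subgroup $Z^H$ contains $[(y,y),(g,1)]=([y,g],1)$ for every $g\in G$. Hence it contains $c$.

*The graph construction.* Let $G=\langle x,t\rangle\in\mathcal K$, and put
$$y=[x,t],\qquad L=\langle x,y\rangle=\langle x,x^t\rangle.$$
Let $m$ be prime or infinite, and let $C_m$ be cyclic of order $m$. Suppose that $L$ is generated by two elements of order $m$, and that a homomorphism $\chi\colon L\to C_m$ satisfies $\chi(y)\neq1$. Put
$$H=C_m\times G,\qquad c=(\chi(y),1),\qquad Z=\{(\chi(l),l):l\in L\}.$$
Then $H\in\mathcal K$, since $C_m$ embeds in $G$. As $Z\cong L$, we can choose $S$ to satisfy condition 1. Condition 2 holds because $C_m\times1$ is central and meets $Z$ trivially. Finally, $Z^H$ contains both $(\chi(y),y)$ and
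$$[(\chi(x),x),(1,t)]=(1,y).$$
Hence it contains $c$.

In case (a), use the diagonal construction with $k=1$.

In cases (b) and (c), choose $x,t$ with $y=[x,t]\ne1$, where $x$ has prime order $p$ in case (b) and $y$ has infinite order in case (c). Replace $G$ by $\langle x,t\rangle$ and put $L=\langle x,y\rangle$. The derived subgroup $L'$ is the normal closure of $[y,x]$ in $L$, so $L'\le[y,G]$.

In case (b), if $y\in L'$, the diagonal construction applies. Otherwise $y$ is nontrivial in $L/L'$. This quotient is an elementary abelian $p$-group, because $L=\langle x,x^t\rangle$. So the graph construction applies with $m=p$.

In case (c), if $y^k\in L'$ for some $k\geq1$, the diagonal construction applies. Otherwise $y$ has infinite order in the finitely generated abelian group $L/L'$. So there is $\chi\colon L\to C_\infty$ with $\chi(y)\ne1$. At least one of $x$ and $xy$ lies outside $\ker\chi$. That element has infinite order and generates $L$ together with $y$. The graph construction therefore applies with $m=\infty$. ∎

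### Proof of Theorem C

Fix $m,H,c,S,Z$ as in Lemma 1. Let $w=v_1\cdots v_r$, with $r\ge1$, be a reduced word in a free group $F$. Each $v_i$ is a free generator or the inverse of one.

We show by induction on $n=0,\dots,r$ that there are a finitely generated $G\in\mathcal K$, a homomorphism $\varphi\colon F\to G$ and elements $x_0,\dots,x_n,d\in G$ with the following properties. Here $A=\langle x_0,\dots,x_{n-1}\rangle$.

- (i) $x_i=x_{i-1}^{\varphi(v_i)}$ for $1\le i\le n$.
- (ii) $d$ has order $m$, and $\langle A,d\rangle=A\times\langle d\rangle$.
- (iii) $d$ does not commute with $x_n$.

This suffices. For $n=r$, the element $d$ commutes with $x_0$ but not with $x_r=x_0^{\varphi(w)}$, so $\varphi(w)\ne1$.

*The case $n=0$.* Here $A=1$. Since $c\in Z^H\setminus Z$, the subgroup $Z$ is not normal in $H$. So some $d\in S$ fails to commute with some $x_0\in H$. Take $G=H$ and any $\varphi$.

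*From $n$ to $n+1$.* The group $A\times\langle d\rangle\times Z$ is a subgroup of $G\times Z$. It also embeds in $A\times H$, by the map that is the identity on $A$ and on $Z$ and sends $d$ to $c$. All three groups are finitely generated members of $\mathcal K$.

Let $G_1\in\mathcal K$ be an amalgam of this span, generated by the two images. Identify the groups with their images. In $G_1$ we have
$$[G,Z]=1,\qquad G\cap Z=1,\qquad [A,H]=1,\qquad d=c\in Z^H.$$

The group $Z^H$ is generated by the $H$-conjugates of elements of $S$. By (iii), one of these conjugates does not commute with $x_n$. Equivalently, there are $z\in S$ and $h\in H$ with
$$[z,x_n^h]\ne1. \tag{1}$$

Put $t=\varphi(v_{n+1})\in G$. Define $\varphi_1\colon F\to G_1$ by $\varphi_1(v_{n+1})=ht$, keeping the values of all other free generators. Put $x_{n+1}=x_n^{ht}$. We check (i)–(iii) for $G_1$ and $\varphi_1$, with $z$ in place of $d$.

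Condition (i) holds for $i=n+1$ by definition. For $i\le n$, only the letters $v_i=v_{n+1}^{\pm1}$ need checking.

- If $v_i=v_{n+1}$, then $x_{i-1}\in A$, so $x_{i-1}^{ht}=x_{i-1}^t=x_i$.
- If $v_i=v_{n+1}^{-1}$, then $i<n$ because $w$ is reduced. So $x_i\in A$, and $x_i^{ht}=x_i^t=x_{i-1}$.

Condition (ii) holds because $z\in S$ has order $m$, the elements $x_0,\dots,x_n$ lie in $G$, and $G\times Z$ embeds in $G_1$.

Finally, $z$ commutes with $t$. Conjugating (1) by $t$ gives $[z,x_{n+1}]\ne1$, which is (iii). ∎

### Proof of Theorem A

The variety of all groups has AP by Schreier's theorem. In an abelian variety, the group
$$(B\times C)/\{(i(a),j(a)^{-1}):a\in A\}$$
amalgamates the span $(i,j)$.

Now let $\mathcal V$ be a nonabelian variety in which all spans of finitely generated groups have amalgams. We show that (a) or (b) holds. Theorem C then shows that $\mathcal V$ is the variety of all groups.

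Choose $G=\langle x,t\rangle\in\mathcal V$ with $y=[x,t]\ne1$. If $y\in[y,G]$, then (a) holds.

Otherwise, factor out $[y,G]$, so that $y$ becomes central and remains nontrivial. Then factor out a subgroup of prime index $p$ in $\langle y\rangle$, so that $y$ has order $p$. Now $[x^p,t]=y^p=1$, so $x^p$ is central.

The subgroup $N=\langle(x^p,x^p)\rangle$ is central in $G\times\langle x\rangle$ and meets $G\times1$ trivially. In $(G\times\langle x\rangle)/N\in\mathcal V$, the element $(x,x)N$ has trivial $p$-th power. Its commutator with $(t,1)N$ is $(y,1)N\ne1$. So (b) holds. ∎

In the two standard constructions just used, the images of $B$ and $C$ meet exactly in the image of $A$. Theorem A therefore also holds if amalgams are required to have this property.

## 3. Lattice-ordered groups

Throughout this section, $\mathcal V$ is a variety of $\ell$-groups with AP, and $\mathcal O$ is the class of its totally ordered members. The class $\mathcal O$ is closed under subgroups, quotients by convex normal subgroups, and ultraproducts. All ultraproducts below use a nonprincipal ultrafilter on the positive integers.

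By Gurchenkov's theorem [8], every member of $\mathcal V$ is a subdirect product of members of $\mathcal O$. Hence roots are unique in members of $\mathcal V$: if $a^k=b^k$ with $k\ge1$, then $a=b$. In particular, $[a,b^k]=1$ implies $[a,b]=1$.

We use the following standard facts about a totally ordered group $G$.

- The convex subgroups form a chain. For $g\ne1$, let $P(g)$ be the least convex subgroup containing $g$. We call such subgroups *principal*.
- The subgroup $P=P(g)$ has a largest proper convex subgroup $P^-$. It is normal in $N_G(P)$, and $P/P^-$ is torsion-free abelian by Hölder's theorem.
- Write $a\ll b$ if $|a|^k<|b|$ for all $k\ge1$, where $|a|=\max(a,a^{-1})$. This holds exactly when $b\ne1$ and $a\in P(b)^-$.
- The order topology makes $G$ a Hausdorff topological group. If $G\ne1$ is discrete, it has a least element greater than $1$, and that element is central.

We first exclude free subgroups from $\mathcal O$. We then show that a nonabelian member would produce one.

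**Lemma 2.** *No member of $\mathcal O$ has a subgroup isomorphic to the free group $F_2$ or to the restricted wreath product $\mathbb Z\wr\mathbb Z$.*

*Proof.* Suppose that $W=\langle x,t\rangle\in\mathcal O$ is one of these groups, with its standard generators. In the wreath product, $x$ lies in the base group. Put $R=\langle x\rangle^W$ and $A=\langle x,x^t,t^2\rangle$.

For every $d\in R$ there is a homomorphism $f_d\colon A\to W$ with
$$x\mapsto x,\qquad x^t\mapsto x^td,\qquad t^2\mapsto t^2.$$
Indeed, in the free case $A$ is free on these three generators. In the wreath case, $A=R\rtimes\langle t^2\rangle$ and $R$ is a free $\mathbb Z[t^{\pm2}]$-module on $x$ and $x^t$.

The group $W$ is countable and has trivial centre, so there are elements $e_n\ne1$ with $e_n\to1$. Put $d_n=e_n$ if $e_n\in R$, and $d_n=[x,e_n]$ otherwise. Since $C_W(x)\le R$, we have $d_n\in R\setminus\{1\}$, and $d_n\to1$.

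By continuity, $f_{d_n}(a)\to a$ for each $a\in A$. So $a>1$ implies $f_{d_n}(a)>1$ for all large $n$. The maps $f_{d_n}$ therefore define an order embedding $f$ of $A$ into the ultrapower $W^*\supseteq W$. It fixes $x$ and $t^2$, and sends $x^t$ to $x^td$, where $d=(d_n)\ne1$.

Choose embeddings $\alpha\colon W\to D$ and $\beta\colon W^*\to D$, with $D\in\mathcal V$ and $\alpha|_A=\beta f$. Then $\alpha(x)=\beta(x)$ and $\alpha(t)^2=\beta(t)^2$. Uniqueness of roots gives $\alpha(t)=\beta(t)$. Hence
$$\beta(x^t)=\alpha(x^t)=\beta(x^td),$$
contradicting $d\ne1$. ∎

**Lemma 3.** *In a member of $\mathcal O$, an element that normalises an abelian subgroup centralises it. Consequently, every metabelian member of $\mathcal O$ is abelian.*

*Proof.* In a metabelian group, a maximal abelian subgroup containing the derived subgroup is normal and equals its own centraliser. So the second statement follows from the first.

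Suppose that $G\in\mathcal O$ has an abelian subgroup $M$, an element $t$ normalising $M$, and an element $x\in M$ with $x^t\ne x$. In this proof we write abelian subgroups additively, with conjugation acting on the right.

*Claim.* For every finite set $\Phi\subseteq\mathbb Z[T]\setminus\{0\}$, some member of $\mathcal O$ has an abelian subgroup $B$, an element $s$ normalising $B$, and an element $b\in B$, such that $bf(s)\ne0$ for all $f\in\Phi$.

Given the claim, an ultraproduct contains elements $b,s$ such that the conjugates of $b$ by the powers of $s$ commute and are linearly independent. Then $\langle b,s\rangle\cong\mathbb Z\wr\mathbb Z$, contrary to Lemma 2.

To prove the claim, let $T$ act as $t$ on $M\otimes\mathbb Q$. If the annihilator of $x$ in $\mathbb Q[T]$ is zero, take $B=M$, $b=x$ and $s=t$. Otherwise let $\mu$ generate the annihilator. Its complex roots are nonzero, since $t$ is invertible.

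Suppose that some root $\lambda$ of $\mu$ is not a root of unity. Choose $k\geq1$ with $f(\lambda^k)\ne0$ for all $f\in\Phi$. Then $\mu$ divides none of the polynomials $f(T^k)$, so $B=M$, $b=x$ and $s=t^k$ work.

In the remaining case, $x(t^k-1)^j=0$ for some $j,k\ge1$. Uniqueness of roots gives $x(t^k-1)\ne0$. Replace $x$ by a suitable $x(t^k-1)^i$ and $t$ by $t^k$, so that
$$xt=x+c,\qquad ct=c,\qquad c\ne0.$$
After changing the sign of $x$ and inverting $t$ if necessary, we have $x,c>0$. Since $x-jc=xt^{-j}>0$ for all $j$, we have $c\ll x$.

Let $r\ge1$ bound the degrees in $\Phi$, and put $n=2^r$. Let $B=\mathbb Z^n$, ordered lexicographically with basis $e_1\gg\dots\gg e_n>0$. For $1\le k\le n/2$ and $0\le j\le k$, define an automorphism $u_{j,k}$ of $B$ by
$$e_iu_{j,k}=\begin{cases}e_i+e_{i+k}&\text{if } i\le j,\\ e_i&\text{if } i>j.\end{cases}$$

For these $j$ and $k$, map $B$ into the ultrapower $G^*$ by
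$$e_i\longmapsto\begin{cases}(\nu^{\,n-i-k}x)_{\nu\ge1}&\text{if } i\le j,\\ (\nu^{\,n-i}c)_{\nu\ge1}&\text{if } i>j.\end{cases}$$
The images commute, are positive, and decrease with respect to $\ll$. So this is an order embedding. Conjugation by $t$ induces $u_{j,k}$ on its image.

Applying AP finitely many times, we obtain $D\in\mathcal V$ containing $B$ as an $\ell$-subgroup, in which every $u_{j,k}$ is induced by conjugation. The same then holds for the transvection
$$\tau_k=u_{k,k}u_{k-1,k}^{-1},$$
which sends $e_k$ to $e_k+e_{2k}$ and fixes the other basis elements.

Choose $s\in D$ inducing $\tau_{2^{r-1}}\cdots\tau_2\tau_1$, where the indices run down through the powers of $2$. Then $e_{2^i}(s-1)=e_{2^{i+1}}$ for $0\le i<r$. Hence
$$e_1(s-1)^i=e_{2^i}\qquad(0\le i\le r),$$
and so $e_1f(s)\ne0$ for all $f\in\Phi$.

Finally, pass to a totally ordered quotient of $D$ in which $e_n$ survives. The kernel meets $B$ in a convex subgroup not containing $e_n$, so $B$ embeds in the quotient. This proves the claim. ∎

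**Lemma 4.** *Every nonabelian $G\in\mathcal O$ contains elements $x\ne1$ and $t$ with $x\ll x^t$.*

*Proof.* We may assume that $G=\langle a,b\rangle$ with $x=[a,b]\ne1$. If $P=P(x)$ were normal, then $G/P^-$ would be metabelian and nonabelian, contrary to Lemma 3. So $P^t\ne P$ for some $t$. After inverting $t$ if necessary, $P\subsetneq P^t$. ∎

**Lemma 5.** *Let $G\in\mathcal O$ and $x,t,z\in G$. Suppose that $x\ll x^t$, that $z\ll x^t$, and that $z$ commutes with $x$ and $t$. Then $z=1$.*

*Proof.* Put $y=x^t$ and $L=\langle x,y,z\rangle\le P(y)$. Reduction modulo $P(y)^-$ gives a homomorphism $\chi\colon L\to\mathbb Z$ with $\chi(y)=1$ and $\chi(x)=\chi(z)=0$. Since $z$ is central in $L$, the map
$$\theta\colon L\to G,\qquad \theta(l)=lz^{\chi(l)},$$
is a homomorphism.

If $\chi(l)=0$, then $\theta(l)=l$. Otherwise $l$ and $\theta(l)$ lie in the same nontrivial coset of the convex subgroup $P(y)^-$, so they have the same sign. Thus $\theta$ is an order embedding.

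By AP there are embeddings $\alpha,\beta\colon G\to D\in\mathcal V$ with $\alpha|_L=\beta\theta$. Identify $G$ with $\beta(G)$. Then $x^{\alpha(t)}=yz$ and $z^{\alpha(t)}=z$. So $u=t^{-1}\alpha(t)$ satisfies
$$[y,u]=z,\qquad [z,u]=[z,y]=1.$$
Hence $\langle y,u\rangle$ is metabelian. By Lemma 3, $z$ vanishes in every totally ordered quotient of $D$. Therefore $z=1$. ∎

**Lemma 6.** *If $P$ is a principal convex subgroup of $G\in\mathcal O$, then $N_G(P)/P$ is abelian.*

*Proof.* Replacing $G$ by $N_G(P)/P^-$, we may assume that $P$ is a nontrivial abelian normal subgroup. By Lemma 3 it is central.

If $G/P$ were nonabelian, Lemma 4 applied to $G/P$ would give $x\notin P$ and $t\in G$ with $x\ll x^t$. Any $z\in P\setminus\{1\}$ would then contradict Lemma 5. ∎

### Proof of Theorem B

Suppose that $\mathcal V$ is nonabelian. Then some member of $\mathcal O$ is nonabelian, and by Lemma 4 it contains $x\ne1$ and $t$ with $x\ll x^t$. Put
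$$G=\langle x^{t^i}:i\in\mathbb Z\rangle.$$

The element $t$ normalises the centre of $G$, so it centralises that centre by Lemma 3. Every $z\in G$ satisfies $z\ll x^{t^{i+1}}$ for some $i$. Lemma 5, applied to $x^{t^i}$ and $t$, now shows that $G$ has trivial centre. By Lemma 3, $G$ has no nontrivial abelian normal subgroup.

A least principal convex subgroup of $G$ would be abelian and normal, so none exists. The principal convex subgroups therefore form a base of open neighbourhoods of $1$, and $G$ is not discrete.

**Step 1.** *If $X\subseteq G\setminus\{1\}$ has $1$ in its closure, then $C_G(X)$ is abelian.*

The group $C_G(X)$ normalises $P(z)$ for each $z\in X$. By Lemma 6, its derived subgroup lies in $\bigcap_{z\in X}P(z)=1$.

**Step 2.** *$C_G(P)=1$ for every principal convex subgroup $P$.*

By Step 1, the groups $C_G(P)$ form a chain of abelian subgroups. Their union is an abelian normal subgroup of $G$, so it is trivial.

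**Step 3.** *For $s\ne1$, the open set $U_s=\{g\in G:[s,s^g]\ne1\}$ is dense.*

Suppose that $U_s$ misses a coset $gP$, with $P$ principal. Put $a=s^g$. Then $s$ centralises the set
$$X=\{(a^d)^{-1}a^e:d,e\in P\}\setminus\{1\}.$$
By Step 2, there are elements $e$ arbitrarily close to $1$ with $a^{-1}a^e\ne1$. So $1$ is in the closure of $X$, and $C_G(X)$ is abelian by Step 1.

The set $X$ is invariant under conjugation by $P$, so $P$ normalises $C_G(X)$. By Lemma 3, $P$ centralises $C_G(X)$, which contains $s$. This contradicts Step 2.

**Step 4.** *Let $S\subseteq G\setminus\{1\}$ be finite. Every neighbourhood of $1$ contains a principal convex subgroup that is normalised by no element of $S$.*

Put $q=|S|+1$. A finite intersection of dense open sets is dense. So by Step 3 we can choose $g_1,\dots,g_q$ successively, with $g_j\in U_sg_i$ for all $i<j$ and all $s\in S$. Then
$$[s^{g_i},s^{g_j}]\ne1\qquad(s\in S,\ i<j).$$

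Choose a principal convex subgroup $Q$ that contains none of these commutators, and such that every $Q^{g_i^{-1}}$ lies in the given neighbourhood. By Lemma 6, for each $s\in S$ at most one of the elements $s^{g_i}$ normalises $Q$. Since $q>|S|$, there is an index $i$ for which no $s^{g_i}$ normalises $Q$. The subgroup $Q^{g_i^{-1}}$ has the required properties.

**Step 5.** *For every nontrivial word $w$ in the free group on $X_1,X_2$, the open set*
$$D_w=\{(g_1,g_2)\in G^2:w(g_1,g_2)\ne1\}$$
*is dense.*

We use induction on the length of $w$. Conjugate words define the same set, so we may assume that $w=v_1\cdots v_n$ is cyclically reduced. By symmetry, we may assume that it involves $X_1$.

Let $\Omega\subseteq G^2$ be nonempty and open. By induction, there is $(g_1,g_2)\in\Omega$ at which every proper nonempty subword of $w$ has a nontrivial value. If $w(g_1,g_2)\ne1$, we are done. So suppose that $w(g_1,g_2)=1$.

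Let $p_i$ be the value of $v_1\cdots v_i$, with $p_0=1$. For $d\in G$, expanding the word gives
$$w(dg_1,g_2)=\prod_{i\in I}p_i\,d^{\varepsilon_i}p_i^{-1}, \tag{2}$$
with the factors in increasing order of $i$. An occurrence $v_j=X_1$ contributes the index $j-1$ with exponent $+1$. An occurrence $v_j=X_1^{-1}$ contributes the index $j$ with exponent $-1$.

The set $I$ is nonempty. No index arises twice, because $w$ is reduced. The indices $0$ and $n$ do not both arise, because $w$ is cyclically reduced. Hence, for $i<j$ in $I$, the element $p_i^{-1}p_j$ is the value of a proper nonempty subword, and so is nontrivial.

By Step 4, choose $d\ne1$ such that $(dg_1,g_2)\in\Omega$ and none of these elements $p_i^{-1}p_j$ normalises $P(d)$. The convex subgroups $p_iP(d)p_i^{-1}$, for $i\in I$, are then distinct. Let $P$ be the largest of them. Exactly one factor in (2) lies outside $P^-$, so the product is nontrivial. Thus $D_w$ meets $\Omega$.

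**Conclusion.** By Step 5, for any finite set of nontrivial words there is a pair in $G^2$ at which none of them vanishes. An ultrapower of $G$ therefore contains $F_2$. This contradicts Lemma 2, so $\mathcal V$ is abelian. ∎

## References

1. M. Abért, *Group laws and free subgroups in topological groups*, arXiv:math/0306364.
2. G. M. Bergman, *On coproducts in varieties, quasivarieties and prevarieties*, arXiv:0806.1750.
3. V. V. Bludov, A. M. W. Glass, V. M. Kopytov and N. Ya. Medvedev, *Unsolved problems in ordered and orderable groups*, arXiv:0906.2621.
4. A. S. Cigoli, J. R. A. Gray and T. Van der Linden, *On the normality of Higgins commutators*, J. Pure Appl. Algebra 219 (2015).
5. A. M. W. Glass, D. Saracino and C. Wood, *Non-amalgamation of ordered groups*, Math. Proc. Cambridge Philos. Soc. 95 (1984), 191–195.
6. W. Fussner and S. Santschi, *Amalgamation in semilinear residuated lattices*, arXiv:2407.21613.
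7. X. García-Martínez and M. Mancini, *Action accessible and weakly action representable varieties of algebras*, arXiv:2503.17326.
8. S. A. Gurchenkov, *Every $\ell$-variety satisfying the amalgamation property is representable*, Math. Slovaca 47 (1997), 221–229.
9. S. V. Ivanov and A. M. Storozhev, *On varieties of groups in which all periodic groups are abelian*, arXiv:math/0312492.
10. L. G. Kovács and M. F. Newman, *Hanna Neumann's problems on varieties of groups*, Proc. Second Internat. Conf. Theory of Groups (Canberra, 1973), 417–431.
11. S. Meskin, *Some varieties without the amalgam embedding property*, Bull. Austral. Math. Soc. 1 (1969).
12. H. Neumann, *Varieties of Groups*, Springer, 1967.
13. A. Yu. Ol'shanskii, *Varieties in which all finite groups are abelian*, Mat. Sb. 126 (1985).
14. K. R. Pierce, *Amalgamations of lattice ordered groups*, Trans. Amer. Math. Soc. 172 (1972), 249–260.
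15. W. B. Powell and C. Tsinakis, *The failure of the amalgamation property for varieties of representable $\ell$-groups*, Math. Proc. Cambridge Philos. Soc. 106 (1989).
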